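\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\In}{In}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{The sharp constant in Berger's antipodal inequality,\\
with applications to closed geodesics and planar separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a continuous self-map of a Riemannian two-sphere moves every point by at least $\mu$, then the area is at least $\frac4\pi\mu^2$. Equality holds only for the antipodal map of a round sphere. This determines the optimal constant in an inequality of Berger from 1977. The method also shows that every Riemannian two-sphere of area $A$ has a closed geodesic of length at most $2\sqrt{\pi A}$, improving Rotman's $4\sqrt{2A}$. Finally, every planar graph on $n$ vertices has a $2/3$-separator of size at most $1.905\sqrt n+8$, and its branchwidth obeys the same bound. The previous constants were $1.971$ and $2.122$.
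\end{abstract}

\section{Introduction}

Throughout, $M$ is the two-sphere and Riemannian metrics are smooth. For a metric $g$ and a continuous map $\alpha\colon M\to M$, put
\[
\mu(\alpha)=\min_{x\in M}d_g(x,\alpha(x)).
\]
Berger \cite[Proposition 2]{Berger} proved that $\Area(g)\ge\frac12\mu(\alpha)^2$ for every smooth fixed-point-free involution $\alpha$. The involution is not assumed to be an isometry. An argument of Croke \cite{Croke02} applies to all continuous maps, with the constant $1/3456$. Dibble and Hoisington \cite{DH} obtained the constant $0.2237$ for continuous self-maps of convex surfaces. No such inequality holds on spheres of dimension at least three \cite{Croke08}.

The optimal constant has been expected to be $4/\pi$, the value for the round sphere. The problem is recorded as open in \cite{DH}, which also describes Croke's infinitesimal result at the round metric. When $\alpha$ is an \emph{isometric} involution, the expected inequality is Pu's systolic inequality for the projective plane \cite{Pu}. We settle the problem for all continuous maps.

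\begin{mainthm}\label{A}
For every Riemannian metric $g$ on $M$ and every continuous $\alpha\colon M\to M$,
\[
\Area(g)\ge\frac4\pi\,\mu(\alpha)^2 .
\]
Equality holds if and only if $g$ has constant curvature and $\alpha$ is its antipodal map.
\end{mainthm}

The proof gives a stronger inequality, Theorem~\ref{width}, which has two further consequences.

Let $L(g)$ be the length of a shortest nontrivial closed geodesic. Croke \cite{Croke88} proved $L\le31\sqrt{\Area}$. Nabutovsky--Rotman and Sabourau lowered the constant, and the best known value is Rotman's $4\sqrt2\approx5.657$ \cite{Rotman}. The value conjectured by Calabi and Croke is $12^{1/4}\approx1.861$.

\begin{mainthm}\label{B}
Every Riemannian two-sphere satisfies $L(g)\le2\sqrt{\pi\Area(g)}<3.545\sqrt{\Area(g)}$.
\end{mainthm}

Suppose the vertices of a graph carry nonnegative weights of sum $1$. A \emph{$2/3$-separator} is a set of vertices whose complement splits into two parts, each of weight at most $2/3$, with no edge between them. For planar graphs on $n$ vertices, the best known bounds on its size are due to Djidjev and Venkatesan \cite{DV}. They are $(\sqrt{2/3}+\sqrt{4/3})\sqrt n+O(1)\approx1.971\sqrt n$ for uniform weights and $2\sqrt n+O(1)$ for general weights. The best known bound on branchwidth is $\sqrt{4.5n}<2.122\sqrt n$, due to Fomin and Thilikos \cite{FT}, building on work of Alon, Seymour and Thomas.

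\begin{mainthm}\label{C}
Let $c=(2\pi/\sqrt3)^{1/2}=1.9046\ldots$. Every vertex-weighted planar graph on $n$ vertices has a $2/3$-separator of size at most $c\sqrt n+8$. Its branchwidth is also at most $c\sqrt n+8$.
\end{mainthm}

We do not claim that the constants in Theorems~\ref{B} and~\ref{C} are optimal.

\paragraph{Method and credits.}
Our argument has parallels with the approach of Briggs and Wells \cite{BW} to filling area. They use a parity lemma to relate separators to crossing paths. A min--max theorem, Menger's, then produces a system of paths which accounts for area. Equilateral triangles translate between area and vertex counts.

We work in the space $M\times M$ of pairs of points. The graph of $\alpha$ plays the role of the separator, and by parity it meets every ``crossing'' $2$-cycle. A min--max over these cycles produces a weighted system of shortest paths. Where Briggs and Wells count vertices on disjoint paths, we bound the rate at which the paths shrink under Ricci flow. This step gives the sharp constant. Theorem~\ref{C} follows by running their equilateral translation in reverse, together with a second parity argument.

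Several other ideas are borrowed. Following a minimal or min--max quantity along Ricci flow goes back to Hamilton and Perelman; see \cite{CM,BBEN,MN}. Differentiating a width along a generic family of metrics is as in \cite{MNS}. The separation argument in the equality case is in the spirit of \cite{AM}. The link between antipodal structures and planar branchwidth is due to Seymour and Thomas \cite{ST}. Min--max theory for the distance function on curves was developed by Ambrozio, Montezuma and Santos. Area bounds for a min--max width of the distance function on spheres are studied in the recent preprint \cite{MR}, whose Theorem~A assumes that there are no stable closed geodesics. I have seen only part of that preprint and use nothing from it.

\section{The width}

Let $X=M\times M$, with projections $\pi_1,\pi_2$. Homology has coefficients in $\Z/2$. Call $U\subset X$ \emph{crossing} if some class $\Sigma\in H_2(U)$ has $\pi_{1*}\Sigma\ne\pi_{2*}\Sigma$. For example, $X$ is crossing. For a continuous $F\colon X\to\R$, define
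\[
m(F)=\inf\{r:\{F<r\}\text{ is crossing}\},\qquad D(g)=m(d_g).
\]
Clearly
\begin{equation}\label{lip}
|m(F)-m(G)|\le\|F-G\|_\infty .
\end{equation}

\begin{lemma}\label{parity}
We have $\inj(g)\le D(g)\le\diam(g)$, and $\mu(\alpha)\le D(g)$ for every continuous $\alpha$.
\end{lemma}

\begin{proof}
The upper bound is clear. On $\{d_g<\inj(g)\}$ the two projections are homotopic along minimizing geodesics, so this set is not crossing.

Suppose $\mu(\alpha)>0$, and identify $M$ with the unit sphere in $\R^3$. If $d_g(x,y)<\mu(\alpha)$, then neither $x$ nor $y$ equals $\alpha(x)$. So on $\{d_g<\mu(\alpha)\}$ both projections are homotopic to $(x,y)\mapsto-\alpha(x)$, by normalized linear interpolation. This set is not crossing either.
\end{proof}

\begin{theorem}\label{width}
Every metric on $M$ satisfies $D(g)^2\le\frac\pi4\Area(g)$. Equality holds if and only if $g$ has constant curvature.
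\end{theorem}

Theorem~\ref{A} follows at once from Lemma~\ref{parity} and Theorem~\ref{width}. Indeed, on a round sphere only the antipodal map moves every point by the diameter.

\begin{lemma}\label{morse}
If $F$ is a Morse function on $X$, then $m(F)$ is the value of $F$ at a critical point of index $2$.
\end{lemma}

\begin{proof}
Suppose not, and put $r=m(F)$. For small $\epsilon$, Morse theory gives $H_2(\{F\le r+\epsilon\},\{F\le r-\epsilon\})=0$. Hence $H_2(\{F\le r-\epsilon\})\to H_2(\{F\le r+\epsilon\})$ is onto. So $\{F\le r-\epsilon\}$ is crossing, a contradiction.
\end{proof}

\section{Weighted systems of shortest paths}

A \emph{segment} is a unit-speed minimizing geodesic $\gamma\colon[0,\ell]\to M$ with $\ell>0$. We topologize segments by the vector $\ell\dot\gamma(0)\in TM$. Write $e_\gamma=\dot\gamma(0)$, $e'_\gamma=\dot\gamma(\ell)$ and $z_\gamma=(\gamma(0),\gamma(\ell))$. For a function $u$ on $M$ and a measure $w$ on segments, put
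\[
\gamma[u]=\int_\gamma u\,ds,\qquad w[u]=\int\gamma[u]\,dw(\gamma).
\]
Orient $M$, let $J$ be rotation by $\pi/2$, and let $K$ be the Gauss curvature. Give $X$ the product metric. For $v=(\xi,\xi')\in T_{z_\gamma}X$, set
\[
p_\gamma(v)=\langle\xi',e'_\gamma\rangle-\langle\xi,e_\gamma\rangle,\qquad
\nu_\gamma(v)=\bigl(\langle\xi,Je_\gamma\rangle,\langle\xi',Je'_\gamma\rangle\bigr)\in\R^2 .
\]
Let $I_\gamma(f)=\int_0^\ell(\dot f^2-Kf^2)\,ds$ be the index form. Define a quadratic form $Q_\gamma$ on $\R^2$ and a number $q(\gamma)$ by
\begin{gather*}
f_{a,b}(s)=\frac{a+b}2+\frac{a-b}2\cos\frac{\pi s}\ell,\qquad Q_\gamma(a,b)=I_\gamma(f_{a,b}),\\
q(\gamma)=\max\{Q_\gamma(1,1),\,Q_\gamma(1,-1)\}.
\end{gather*}

\begin{lemma}\label{curv}
Every segment of length $\ell$ satisfies $\gamma[K]+q(\gamma)\le\pi^2/\ell$. If equality holds, then $K=\pi^2/\ell^2$ along $\gamma$.
\end{lemma}

\begin{proof}
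We have
\[
\gamma[K]+Q_\gamma(1,1)=0,\qquad
\gamma[K]+Q_\gamma(1,-1)=\frac{\pi^2}\ell-I_\gamma\Bigl(\sin\frac{\pi s}\ell\Bigr).
\]
Since $\gamma$ minimizes, $I_\gamma\ge0$ on functions vanishing at both ends. This gives the inequality. In the equality case, $\sin(\pi s/\ell)$ is in the kernel of this nonnegative form, so it solves $\ddot f+Kf=0$.
\end{proof}

Call $w$ \emph{admissible for $g$} if it is a probability measure on the segments of length $D(g)$ and $\int q\,dw\ge0$. By Lemma~\ref{curv},
\begin{equation}\label{adm}
w[K]\le\pi^2/D(g)\qquad\text{for every admissible }w.
\end{equation}
The admissible measures form a convex, weakly compact set. If $g_k\to g$ smoothly and $w_k$ is admissible for $g_k$, then a subsequence of $w_k$ converges to a measure admissible for $g$.

A \emph{conformal path} is a smooth family of metrics $g_t$, $t\in[t_-,t_+]$, with $\partial_tg_t=2u_tg_t$ for functions $u_t$. We write $d_t$ for its distance functions. By \eqref{lip}, $D(g_t)$ is Lipschitz in $t$.

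The next lemma is the min--max step. The perturbation $\psi$ will be needed in Section~\ref{secmvt}.

\begin{lemma}\label{crit}
Let $g_t$ be a conformal path, let $0<\iota<\frac15\min_t\inj(g_t)$, and let $\psi\in C^\infty(X)$ satisfy $\|\psi\|_\infty\le\iota$. Then there are a time $t$, a point $z\in X$, a probability measure $w$ on the $g_t$-segments with $z_\gamma=z$, and a $2$-plane $T\subset T_zX$ such that, in the metric $g_t$:
\begin{enumerate}
\item[(a)] $d_t(z)+\psi(z)=m(d_t+\psi)$;
\item[(b)] $\int p_\gamma\,dw=-d\psi_z$;
\item[(c)] $p_\gamma(v)=-d\psi_z(v)$ for all $v\in T$ and $\gamma\in\supp w$;
\item[(d)] $\int Q_\gamma(\nu_\gamma(v))\,dw+\nabla^2\psi(v,v)\ge0$ for all $v\in T$;
\item[(e)] $w[u_t]\le\bigl(m(d_{t_+}+\psi)-m(d_{t_-}+\psi)\bigr)/(t_+-t_-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: smooth upper bounds for the distance.}
The pairs $(\gamma,t)$, where $\gamma$ is a $g_t$-segment of length at least $\iota$, form a compact space. Fix such a pair, and let $\exp$ refer to $g_t$.

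For $v\in T_{z_\gamma}X$, let $V$ be the field along $\gamma$ with end values $v$, whose tangential component is affine in $s$ and whose normal component is $f_{\nu_\gamma(v)}$. Let $\mathcal L(\exp v,t')$ be the $g_{t'}$-length of the curve $s\mapsto\exp_{\gamma(s)}V(s)$. This defines a smooth function for $|v|<r_0$, with $r_0$ independent of the pair. It satisfies $\mathcal L(z,t')\ge d_{t'}(z)$. At $(z_\gamma,t)$ the first and second variation formulas give
\begin{equation}\label{jets}
\mathcal L=d_t(z_\gamma),\quad d_z\mathcal L=p_\gamma,\quad
\nabla_z^2\mathcal L(v,v)=Q_\gamma(\nu_\gamma(v)),\quad \partial_{t'}\mathcal L=\gamma[u_t].
\end{equation}

Embed $X$ in a Euclidean space and fix $C_0>\max_t\diam(g_t)$. Let $\chi\in[0,1]$ be a fixed cutoff function of $|v|$, equal to $1$ near $0$ and to $0$ for $|v|\ge r_0/2$. Put
\[
f_{(\gamma,t)}(z,t')=\chi\mathcal L+(1-\chi)C_0+|z-z_\gamma|^4+(t'-t)^2 .
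\]
This function is smooth on $X\times[t_-,t_+]$ and also satisfies \eqref{jets}. It is at least $d_{t'}(z)$, with equality only at $(z_\gamma,t)$.

Add one more smooth function $f_*$ with $d_{t'}<f_*<d_{t'}+\iota$. We obtain a family $(f_\omega)_{\omega\in\Omega}$, with $\Omega$ compact and $\omega\mapsto f_\omega$ continuous in $C^2$. Let $\hat d_t=\min_\omega f_\omega(\cdot,t)$. Then $d_t\le\hat d_t<d_t+\iota$, and $\hat d_t=d_t$ where $d_t\ge\iota$. So $\hat d_t+\psi$ and $d_t+\psi$ have the same sublevel sets at levels above $3\iota$. By Lemma~\ref{parity},
\begin{equation}\label{same}
m(\hat d_t+\psi)=m(d_t+\psi)>4\iota .
\end{equation}

\emph{Step 2: Morse approximation.}
Take a dense sequence $(\omega_i)$ in $\Omega$, and put
\[
F_k=-\frac1k\log\sum_{i=1}^k\exp(-kf_{\omega_i}).
\]
This differs from $\min_{i\le k}f_{\omega_i}$ by at most $(\log k)/k$, so $F_k\to\hat d$ uniformly. By the theorems of Sard and Fubini, there are linear functions $\lambda_k\to0$ on the ambient space such that $G_k(\cdot,t)=F_k(\cdot,t)+\psi+\lambda_k$ is Morse for almost every $t$.

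The function $m_k(t)=m(G_k(\cdot,t))$ is Lipschitz. So we can choose an interior time $t_k$ at which $G_k$ is Morse, $m_k$ is differentiable, and
\[
m_k'(t_k)\le\frac{m_k(t_+)-m_k(t_-)}{t_+-t_-}.
\]
Near $t_k$ the critical points form finitely many smooth branches, each of constant index. By Lemma~\ref{morse}, one branch of index $2$ has value $m_k(t)$ along a sequence of times $t\ne t_k$ tending to $t_k$. Its position $z_k$ at time $t_k$ therefore satisfies
\[
G_k(z_k,t_k)=m_k(t_k),\qquad\partial_tG_k(z_k,t_k)=m_k'(t_k).
\]
Since $\dim X=4$, the Hessian of $G_k(\cdot,t_k)$ at $z_k$ is positive on some $2$-plane $T_k$.

\emph{Step 3: the limit.}
Let $w_k$ be the probability measure on $\Omega$ giving each $\omega_i$, $i\le k$, weight proportional to $\exp(-kf_{\omega_i}(z_k,t_k))$. At $(z_k,t_k)$, each first derivative of $F_k$ is the $w_k$-average of the same derivative of $f_\omega$. At that point we also have
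\begin{align}
\int f_\omega\,dw_k&\le F_k+\frac{\log k}k,\label{ent}\\
\nabla^2F_k(v,v)&=\int\nabla^2f_\omega(v,v)\,dw_k-k\Var_{w_k}\bigl(df_\omega(v)\bigr).\label{hess}
\end{align}
Inequality \eqref{ent} says that the entropy of $k$ weights is at most $\log k$.

Pass to a subsequence along which $(t_k,z_k,w_k,T_k)\to(t,z,w,T)$. Then $\hat d_t(z)+\psi(z)$ equals the value in \eqref{same}. So $d_t(z)>\iota$, and (a) holds. By \eqref{ent}, $w$ is supported where $f_\omega(z,t)=d_t(z)$, that is, on pairs $(\gamma,t)$ with $z_\gamma=z$. The first derivatives and \eqref{jets} now give (b) and (e).

For unit $v\in T_k$, positivity of $\nabla^2G_k(v,v)$ and \eqref{hess} give $\Var_{w_k}(df_\omega(v))=O(1/k)$. Hence for $v\in T$ the continuous function $\gamma\mapsto p_\gamma(v)$ is constant on $\supp w$. With (b), this gives (c). Dropping the variance term in \eqref{hess} and passing to the limit gives (d).
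\end{proof}

\begin{lemma}\label{dich}
Suppose $(z,w,T)$ satisfies (b), (c), (d) with $\psi=0$, where $z=(x,y)$. Then one of the following holds.
\begin{enumerate}
\item[(i)] There is a linear isometry $R\colon T_xM\to T_yM$ with $e'_\gamma=Re_\gamma$ for all $\gamma\in\supp w$, and $\int q\,dw\ge0$.
\item[(ii)] The measure $w$ is a convex combination of at most two measures, each giving weight $\frac12$ to the two halves, from $x$ to $y$, of a simple closed geodesic of length $2d(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (c), the vectors $(-e_\gamma,e'_\gamma)$ with $\gamma\in\supp w$ lie in the plane $T^\perp$. They are null vectors of the quadratic form $|\xi|^2-|\xi'|^2$.

Suppose this form vanishes on $T^\perp$. Then $T^\perp=\{(-\xi,R\xi)\}$ for an isometry $R$. So $T=\{(\xi,R\xi)\}$ and $e'_\gamma=Re_\gamma$. We have $\nu_\gamma(\xi,R\xi)=\langle\xi,Je_\gamma\rangle\,(1,\det R)$. Summing (d) over an orthonormal basis of vectors $\xi$ gives $\int Q_\gamma(1,\det R)\,dw\ge0$. Thus (i) holds.

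Otherwise the form has at most two null lines in $T^\perp$. Each contains exactly two vectors of norm $\sqrt2$, and each such vector comes from at most one segment. By (b), opposite vectors have equal weight. Two segments with opposite vectors join smoothly at both ends to form a closed geodesic. It is simple, since distinct segments with the same endpoints have disjoint interiors. Thus (ii) holds.
\end{proof}

\section{A mean value theorem for the width}\label{secmvt}

\begin{theorem}\label{mvt}
For every conformal path there are a time $t\in[t_-,t_+]$ and a measure $w$, admissible for $g_t$, such that
\[
w[u_t]\le\frac{D(g_{t_+})-D(g_{t_-})}{t_+-t_-}.
\]
\end{theorem}

The obstacle is case (ii) of Lemma~\ref{dich}, where $w$ need not be admissible. We first arrange that only one closed geodesic can occur there. Call a metric \emph{generic} if any two simple closed geodesics of equal length have the same image.

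\begin{lemma}\label{generic}
For every conformal path $g_t$ there are functions $h$, arbitrarily small in $C^\infty(M)$, such that $e^{2h}g_t$ is generic for almost every $t$.
\end{lemma}

\begin{proof}
Choose smooth functions $h_j$ with dense span in $C(M)$ and $\|h_j\|_{C^j}\le2^{-j}$. Give $[-1,1]^{\mathbb N}$ the uniform product probability measure. For $\lambda$ in this cube, put $h_\lambda=\sum\lambda_jh_j$ and $g_{t,\lambda}=e^{2h_\lambda}g_t$. These metrics form a compact family. Let $\iota>0$ be smaller than all their injectivity radii.

Let $B_{j,N}$ be the set of $(t,\lambda)$ for which $g_{t,\lambda}$ has closed geodesics $\Gamma,\Gamma'$ of a common length $\ell<N\iota$ with $\int_\Gamma h_j\ne\int_{\Gamma'}h_j$. This set is $\sigma$-compact, hence measurable. We show that it is null.

Fix $t$ and all coordinates of $\lambda$ except $s=\lambda_j$. For a cyclic $N$-tuple $P=(x_i)$ of points of $M$, put $E(P,s)=\sum_i d(x_i,x_{i+1})^2$. This is smooth on the open set where all these distances are less than $\iota$. Within that domain,
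\[
H=\{(P,P',s):E(P,s)=E(P',s),\ \partial_sE(P,s)\ne\partial_sE(P',s)\}
\]
is a smooth hypersurface.

Equally spaced points on $\Gamma$ form a critical point of $E(\cdot,s)$, with $E=\ell^2/N$ and $\partial_sE=\frac{2\ell}N\int_\Gamma h_j$. The same holds for $\Gamma'$. So a parameter in $B_{j,N}$ gives a point of $H$ at which the differential of the defining equation is a nonzero multiple of $ds$. This is a critical point of $s|_H$. By Sard's theorem, such values of $s$ form a null set. By Fubini's theorem, $B_{j,N}$ is null.

Outside $\bigcup B_{j,N}$, closed geodesics of equal length have the same length measure on $M$, and so the same image. Hence almost every $h_\lambda$ has the required property. Finally, every $C^\infty$-neighbourhood of $0$ contains $h_\lambda$ for a set of $\lambda$ of positive measure.
\end{proof}

In case (ii) one can slide the pair $(x,y)$ along the closed geodesic. If the two halves always remain minimizing, averaging gives an admissible measure. If they do not, sliding provides an extra direction of descent. We detect it with an exponential barrier, as in Hopf's maximum principle.

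\begin{prop}\label{deriv}
Let $t_0$ be an interior time of a conformal path. Suppose $g=g_{t_0}$ is generic and $t\mapsto D(g_t)$ has a derivative $D'$ at $t_0$. Then some admissible measure $w$ for $g$ satisfies $w[u_{t_0}]\le D'$.
\end{prop}

\begin{proof}
Write $D=D(g)$ and $u=u_{t_0}$, and suppose there is no such measure.

\emph{Step 1: reduction to one closed geodesic.}
Fix any $\psi\in C^\infty(X)$. For large $k$, apply Lemma~\ref{crit} to the perturbation $k^{-2}\psi$ on the interval $[t_0,t_0+1/k]$. This gives $(t_k,z_k,w_k,T_k)$. Pass to a subsequence with limit $(t_0,z,w,T)$. By \eqref{lip}, (a) and (e), we have $d_g(z)=D$ and $w[u]\le D'$. The limit satisfies (b), (c), (d) with zero perturbation. For (c), note that each point of $\supp w$ is a limit of points of $\supp w_k$.

By assumption $w$ is not admissible, so case (ii) of Lemma~\ref{dich} holds. As $g$ is generic, it has exactly one simple closed geodesic of length $2D$. Parametrize it by arclength as $\Gamma\colon\R/2D\Z\to M$, and consider the compact set
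\[
S=\{\tau:d_g(\Gamma(\tau),\Gamma(\tau+D))=D\}.
\]
For $\tau\in S$, let $w^\tau$ give weight $\frac12$ to each half of $\Gamma$ from $\Gamma(\tau)$ to $\Gamma(\tau+D)$. We have shown that, whatever $\psi$ is, $w=w^\tau$ for some $\tau\in S$.

\emph{Step 2: two consequences.}
The number $w^\tau[u]=\frac12\int_\Gamma u$ does not depend on $\tau$, and it is at most $D'$. So no $w^\tau$, and no average of these measures, is admissible.

First, $S$ is not the whole circle. Otherwise, let $\bar w$ be the uniform average of the $w^\tau$. Since $\cos^2$ and $\sin^2$ have the same mean, averaging over $\tau$ gives
\[
\int q\,d\bar w\ge\int I_\gamma\Bigl(\cos\frac{\pi s}D\Bigr)d\bar w=\int I_\gamma\Bigl(\sin\frac{\pi s}D\Bigr)d\bar w\ge0 .
\]
So $\bar w$ would be admissible.

Second, the forms $Q^\tau=\int Q_\gamma\,dw^\tau$ satisfy
\begin{equation}\label{neg}
Q^\tau(1,1)<0,\qquad Q^\tau(1,-1)<0\qquad(\tau\in S).
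\end{equation}
By compactness, there is $\eta>0$, independent of $\psi$, such that
\begin{equation}\label{gap}
\tau\in S,\quad a^2+b^2=1,\quad Q^\tau(a,b)\ge0\quad\Longrightarrow\quad|a^2-\tfrac12|\ge\eta .
\end{equation}

\emph{Step 3: the planes $T$ and $T_k$.}
Write $w=w^\tau$, $Q=Q^\tau$, $e=\dot\Gamma(\tau)$ and $e'=\dot\Gamma(\tau+D)$. Let $\gamma_0$ be the forward half of $\Gamma$. By (c),
\[
T\subset\ker p_{\gamma_0}=\operatorname{span}\{(e,e'),(Je,0),(0,Je')\}.
\]
The other half has normal map $-\nu_{\gamma_0}$. So (d) says that $Q(\nu_{\gamma_0}(v))\ge0$ on $T$. By \eqref{neg}, the map $\nu_{\gamma_0}\colon T\to\R^2$ is not onto, and therefore $(e,e')\in T$. Thus $T$ has an orthonormal basis
\[
v_1=\tfrac1{\sqrt2}(e,e'),\qquad v_2=(aJe,bJe'),\qquad\text{with }Q(a,b)\ge0 .
\]
The identity $Q(a,b)+Q(b,a)=\frac12(a+b)^2Q(1,1)+\frac12(a-b)^2Q(1,-1)$ and \eqref{neg} give
\begin{equation}\label{swap}
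Q(b,a)<0 .
\end{equation}

On $T$, the form $(\xi,\xi')\mapsto|\xi|^2$ has eigenvectors $v_1,v_2$. Its eigenvalues $\frac12$ and $a^2$ are distinct by \eqref{gap}. Working in the metric $g_{t_k}$, we can therefore diagonalize this form on $T_k$ in an orthonormal basis $v_1^k\to v_1$, $v_2^k\to v_2$. The first components of these two vectors are orthogonal, and hence so are the second components. Suppressing $k$, we may write
\[
v_1^k=(a_1E,b_1E'),\qquad v_2^k=(a_2JE,b_2JE'),\qquad a_i^2+b_i^2=1 .
\]
Here $E,E'$ are unit vectors, $a_1,b_1\to1/\sqrt2$ and $(a_2,b_2)\to(a,b)$. In particular, $|a_1^2-a_2^2|\ge\eta/2$ for large $k$.

\emph{Step 4: the second variation in the sliding direction.}
Put $\sigma_k=k^{-2}|d\psi_{z_k}|$. In this step $k$ is large, and the constants in $O(\cdot)$ depend only on $g$ and $\eta$, not on $\psi$.

For $\gamma\in\supp w_k$, write $e_\gamma=\cos\theta\,E+\sin\theta\,JE$ and $e'_\gamma=\cos\theta'\,E'+\sin\theta'\,JE'$. Property (c) gives
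\begin{equation}\label{angles}
|b_1\cos\theta'-a_1\cos\theta|\le\sigma_k,\qquad|b_2\sin\theta'-a_2\sin\theta|\le\sigma_k .
\end{equation}
Set $\rho=b_2\sin\theta+a_2\sin\theta'$. The second inequality and $a_2^2+b_2^2=1$ give
\[
\sin\theta=b_2\rho+O(\sigma_k),\qquad\sin\theta'=a_2\rho+O(\sigma_k).
\]
The first inequality gives $b_1^2\cos^2\theta'-a_1^2\cos^2\theta=O(\sigma_k)$. Substitute the two sines and use $a_1^2b_2^2-b_1^2a_2^2=a_1^2-a_2^2$. The result is
\[
(a_1^2-a_2^2)\rho^2=a_1^2-b_1^2+O(\sigma_k).
\]
So $\rho^2$ varies by only $O(\sigma_k)$ over $\supp w_k$. Let $r_k\ge0$ be one of its values. We have
\[
\nu_\gamma(v_1^k)=(-a_1\sin\theta,-b_1\sin\theta')=-\rho\,(a_1b_2,\,b_1a_2)+O(\sigma_k),
\]
and therefore
\[
\int Q_\gamma(\nu_\gamma(v_1^k))\,dw_k=r_k\int Q_\gamma(a_1b_2,\,b_1a_2)\,dw_k+O(\sigma_k).
\]
The integral on the right tends to $\frac12Q(b,a)$, which is negative by \eqref{swap}. So for large $k$ the left side is at most $C\sigma_k$, where $C$ is independent of $\psi$. Insert this in (d), multiply by $k^2$, and let $k\to\infty$. We obtain
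\begin{equation}\label{barrier}
C|d\psi_z|+\nabla^2\psi(v_1,v_1)\ge0 .
\end{equation}

\emph{Step 5: the choice of $\psi$.}
The set $S$ lies in a proper closed arc of the circle, and $\Gamma$ is embedded. So there is $\phi\in C^\infty(M)$ with $(\phi\circ\Gamma)'=1$ on $S$. Take
\[
\psi(x,y)=-\exp(\Lambda\phi(x)),\qquad\Lambda>2C\|d\phi\|_\infty+\|\nabla^2\phi\|_\infty .
\]
After division by $\Lambda\exp(\Lambda\phi)$, inequality \eqref{barrier} reads
\[
C|d\phi|-\tfrac12\bigl(\Lambda+\nabla^2\phi(e,e)\bigr)\ge0 .
\]
This contradicts the choice of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mvt}]
Take $h$ from Lemma~\ref{generic}. The family $e^{2h}g_t$ is a conformal path with the same functions $u_t$, and its width is Lipschitz in $t$. On a set of times of positive measure, the derivative of this width exists and is at most its mean. Choose such a time at which the metric is generic, and apply Proposition~\ref{deriv}. Now let $h\to0$ and take a convergent subsequence of the resulting times and measures.
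\end{proof}

\section{Proof of Theorem~\ref{width}}

\paragraph{The inequality.}
Let $A=\Area(g)$. We use the theorem of Hamilton \cite{Hamilton} and Chow \cite{Chow}: the Ricci flow $\partial_tg_t=-2K_{g_t}g_t$ with $g_0=g$ exists for $0\le t<A/8\pi$, has area $A-8\pi t$, and converges to a round metric after rescaling to constant area. In particular, $D(t):=D(g_t)\le\diam(g_t)$ tends to $0$ as $t\to A/8\pi$.

On compact time intervals the flow is a conformal path with $u_t=-K_{g_t}$. By Theorem~\ref{mvt} and \eqref{adm}, each interval $[t_-,t_+]$ contains a time $t$ with
\[
\frac{D(t_+)-D(t_-)}{t_+-t_-}\ge-\frac{\pi^2}{D(t)}.
\]
So the locally Lipschitz function $D(t)^2$ has derivative at least $-2\pi^2$ almost everywhere. Integrating up to the extinction time gives
\[
D(g)^2\le2\pi^2\cdot\frac A{8\pi}=\frac\pi4A .
\]

\paragraph{Equality.}
A round metric has $\inj=\diam$, so it gives equality by Lemma~\ref{parity}.

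Conversely, suppose $D=D(g)$ satisfies $D^2=\pi A/4$. Let $u$ be a smooth function with area mean $\bar u$. The inequality just proved gives
\[
D(e^{2tu}g)\le D\bigl(1+t\bar u+O(t^2)\bigr).
\]
Apply Theorem~\ref{mvt} to this path on $[0,\epsilon]$ and let $\epsilon\to0$. We obtain an admissible $w$ for $g$ with $w[u]\le D\bar u$.

The functionals $u\mapsto w[u]$, with $w$ admissible, form a convex weakly compact set of measures on $M$. We have just shown that no smooth function strictly separates this set from the functional $u\mapsto D\bar u$. Smooth functions are dense in $C(M)$. So the Hahn--Banach theorem gives a single admissible $w$ with
\[
w[u]=D\bar u\qquad\text{for all }u\in C(M).
\]
By Gauss--Bonnet, $w[K]=4\pi D/A=\pi^2/D$. Since $\int q\,dw\ge0$, equality holds in Lemma~\ref{curv} for $w$-almost every segment. So $u=(K-\pi^2/D^2)^2$ satisfies $w[u]=0$. Hence $\bar u=0$, and $K$ is constant. This proves Theorems~\ref{width} and~\ref{A}.\qed

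\section{Short closed geodesics}

\begin{proof}[Proof of Theorem~\ref{B}]
By Theorem~\ref{width}, it suffices to prove $L(g)\le4D$, where $D=D(g)$. We may assume that there is no closed geodesic of length at most $2D$.

Apply Lemma~\ref{crit} to the constant path with $\psi=0$. Case (i) of Lemma~\ref{dich} must hold. By (b), the origin lies in the convex hull of the vectors $e_\gamma$, $\gamma\in\supp w$. No two of them are opposite, since the corresponding segments would form a closed geodesic of length $2D$. By Carath\'eodory's theorem, three of them have the origin in the interior of their convex hull. The same is then true of the three terminal vectors $Re_\gamma$. So these three segments divide $M$ into closed discs $\Omega_1,\Omega_2,\Omega_3$. Each has perimeter $2D$, two geodesic sides, and two angles less than $\pi$.

The rest is a standard sweepout argument; compare \cite{Croke88,Rotman}. It uses two known facts.
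\begin{itemize}
\item Birkhoff's curve shortening, applied to the boundary of a disc with geodesic sides and angles less than $\pi$, stays in the disc and does not increase length. Either it subconverges to a nontrivial closed geodesic, or it yields a contraction to a point through geodesic polygons with a bounded number of sides \cite[Section 2]{Croke88}.
\item Consider loops of mod $2$ one-cycles on a closed surface that are continuous in the flat topology, have no concentration of mass, and sweep out the fundamental class. The infimum of their maximal length, the first Almgren--Pitts width, is a nonempty sum of lengths of closed geodesics \cite[Theorem 1.2]{ChM}. On the sphere this goes back to Calabi and Cao.
\end{itemize}
By the first fact, $\partial\Omega_i$ contracts inside $\Omega_i$ through cycles $Z_i(s)$ of length at most $2D$, with $Z_i(0)=\partial\Omega_i$ and $Z_i(1)=0$. This contraction sweeps out $\Omega_i$ mod $2$.

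Follow $Z_1(1-s)+Z_2(1-s)$ from $0$ to $\partial\Omega_1+\partial\Omega_2=\partial\Omega_3$, and then follow $Z_3(s)$ back to $0$. This loop sweeps out $\Omega_1+\Omega_2+\Omega_3=[M]$ by cycles of length at most $4D$. Mass does not concentrate, because the cycles consist of boundedly many geodesic arcs of bounded length. The second fact gives $L(g)\le4D$.
\end{proof}

\section{Planar graphs}

Put $k=c\sqrt n+8$. Theorem~\ref{C} is trivial if $n\le k$. Otherwise, by adding edges, we may assume that the graph $G$ is a simplicial triangulation of the sphere. It has $2n-4$ faces. Regard sets of faces and sets of edges as mod $2$ chains. Call a set $R$ of faces \emph{short} if $|\partial R|\le k$.

\begin{lemma}\label{cover}
Suppose some short sets are declared small. Assume that every single face is small, and that for each short $R$ at least one of $R$ and its complement is small. Then three small sets, not necessarily distinct, cover all faces.
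\end{lemma}

\begin{proof}
Suppose not. Then every $1$-cycle $z$ with $|z|\le k$ bounds exactly one small set $\In(z)$, and $\In(0)=0$. If $z$, $z'$ and $z+z'$ each have at most $k$ edges, then
\begin{equation}\label{add}
\In(z)+\In(z')=\In(z+z').
\end{equation}
Indeed, the sum of these three sets is a $2$-cycle. It is not the set of all faces, so it is zero.

Make each face a unit equilateral triangle. The resulting sphere has area $\frac{\sqrt3}2(n-2)$. Let $d$ be its distance function. Smoothing the cone points changes distances and area arbitrarily little. So Theorem~\ref{width} and \eqref{lip} give
\[
m(d)^2\le\frac{\pi\sqrt3}8(n-2)<r^2,\qquad\text{where }r=\frac{\sqrt3}4c\sqrt n .
\]
Thus the open set $\{d<r\}$ contains a simplicial mod $2$ two-cycle $\Sigma$ whose two projections are not homologous. Subdivide $\Sigma$ until $\pi_1$ and $\pi_2$ have simplicial approximations $f$ and $h$. Then $f_\#\Sigma+h_\#\Sigma\ne0$.

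Let $v$ be a vertex of $\Sigma$. Extend the graph distance from $f(v)$ affinely over each face. Its values at the three vertices of a face are integers differing by at most $1$. So the extension is $(2/\sqrt3)$-Lipschitz for $d$. The points $f(v)$ and $\pi_1(v)$ lie in a common face, as do $h(v)$ and $\pi_2(v)$. Hence $G$ has a path $P_v$ from $f(v)$ to $h(v)$ with
\[
|P_v|\le\frac2{\sqrt3}r+2=\frac k2-2 .
\]

For an edge $uv$ of $\Sigma$, put $z_{uv}=P_u+P_v+f_\#(uv)+h_\#(uv)$. This is a cycle with at most $k-2$ edges. For a triangle $\Delta=uvw$ of $\Sigma$,
\[
z_{uv}+z_{vw}=z_{wu}+\partial f_\#\Delta+\partial h_\#\Delta .
\]
Both this cycle and $z_{wu}+\partial f_\#\Delta$ differ from $P_u+P_w$ by at most four edges, so both have at most $k$ edges. Each of $f_\#\Delta$ and $h_\#\Delta$ is a single face or zero. Three applications of \eqref{add} give
\[
\In(z_{uv})+\In(z_{vw})+\In(z_{wu})=f_\#\Delta+h_\#\Delta .
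\]
Sum over the triangles of $\Sigma$. Every edge lies in an even number of them, so $f_\#\Sigma+h_\#\Sigma=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
For a set $R$ of faces, let $V(R)$ be the set of their vertices. If $R$ is short, then $\{V(R),V(R^c)\}$ is a separation of $G$. The intersection of its two sides is the vertex set of $\partial R$, which has at most $|\partial R|\le k$ elements.

\emph{Separators.} Move the weight of each vertex to one incident face. If a face has weight greater than $2/3$, its three vertices form a $2/3$-separator. If a short set $R$ has weight in $[1/3,2/3]$, the vertices of $\partial R$ form one. If neither happens, declare the short sets of weight less than $1/3$ to be small. The hypotheses of Lemma~\ref{cover} hold, but three such sets cannot cover all faces. This is a contradiction.

\emph{Branchwidth.} Suppose the branchwidth exceeds $k$. The duality theorem of Robertson and Seymour \cite{RS} then gives a tangle: a choice of one side of each separation of order at most $k$, such that $G$ is not the union of the subgraphs induced on three chosen sides. Declare a short set $R$ small if $V(R)$ is the chosen side of $\{V(R),V(R^c)\}$. If $R$ is a single face, then $V(R^c)=V(G)$ cannot be chosen, so $R$ is small. Lemma~\ref{cover} gives three small sets covering all faces. The corresponding induced subgraphs cover $G$, a contradiction.
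\end{proof}

\end{document}
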